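\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Rad}{Rad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gr}{gr}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\psl}{\mathfrak{psl}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
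\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\ve}{\varepsilon}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{TC}{Theorem C}
\newtheorem*{TD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\theoremstyle{remark}
\newtheorem{remarks}[lemma]{Remarks}
\renewcommand{\labelenumi}{(\roman{enumi})}
\subjclass[2020]{17B50, 17B45, 20G05}
\title[The first Kac--Weisfeiler conjecture for algebraic groups]{On the first Kac--Weisfeiler conjecture for algebraic groups and the subalgebra structure of generic stabilisers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the first Kac--Weisfeiler conjecture for the Lie algebra of every linear algebraic group over an algebraically closed field of characteristic $p>5$. For arbitrary groups it was previously known only when $p$ is large compared with the group.

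The obstacle is that the stabilisers met in Clifford theory need not be smooth. Our main tool is a structure theorem for the Lie algebras of generic stabilisers, which holds independently of the rank. We also determine the possible chief factors of subalgebras of small linear Lie algebras.
\end{abstract}
\maketitle
{\small\tableofcontents}

\section{Introduction}

Let $\g$ be a finite-dimensional restricted Lie algebra over an algebraically closed field $k$ of characteristic $p>0$. The simple $\g$-modules have bounded dimension, and we write $M(\g)$ for the largest dimension that occurs. Each $\chi\in\g^*$ gives an alternating form $B_\chi(x,y)=\chi([x,y])$ on $\g$. Let $2d(\g)$ be the largest rank of these forms, so that $2d(\g)=\dim\g-\ind\g$. In 1971 Kac and Weisfeiler \cite{WK71} conjectured that
\[M(\g)=p^{d(\g)}.\tag{KW1}\]

The problem grew out of the study of solvable and of reductive Lie algebras; for the former see \cite{WK71,Str78}. Premet and Skryabin \cite{PSk99} proved that $M(\g)\geq p^{d(\g)}$ always, with equality if some $\chi$ has a toral stabiliser. Martin, Stewart and Topley \cite{MST19} proved (KW1) for restricted subalgebras of $\gl_n$ when $p$ exceeds an unspecified bound depending on $n$. Recently Shi \cite{Shi26} proved it whenever $p>\dim\g$. The case of Lie algebras of algebraic groups is also studied in the thesis of Scalese \cite{Sca}.

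There is a reason why bounds depending on the group appear. In characteristic zero one studies the representations of an arbitrary algebraic group by passing repeatedly to the stabiliser of a character of a normal subgroup \cite{Duf82}. In characteristic $p$ such a stabiliser is a group scheme which may fail to be smooth, and its Lie algebra may involve any simple Lie algebra at all. The smoothness theorems of Herpel and Stewart \cite{HS16}, and of Martin, Stewart and Topley \cite{MST}, remove the difficulty once $p$ is large compared with the group. The examples in \cite[\S11]{HS16} show that a hypothesis of this kind is needed for smoothness. We therefore do without smoothness, and control the Lie algebras of the \emph{generic} stabilisers directly. This gives a bound on $p$ which does not depend on the group.

\begin{TA}
Let $G$ be any smooth affine algebraic group over an algebraically closed field of characteristic $p>5$. Then (KW1) holds for $\Lie(G)$.

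More generally, (KW1) holds for any restricted Lie algebra which has a $p$-nilpotent ideal with quotient the Lie algebra of a reductive group.
\end{TA}

\begin{remarks}
(a). No assumption is made on the rank of $G$, on its unipotent radical, or on the existence of a Levi factor.

(b). An equivalent form of the conclusion is that the centre of the enveloping algebra $\U(\g)$ has rank $p^{\ind\g}$ over the $p$-centre. Indeed, $\U(\g)$ has rank $M(\g)^2$ over the former and $p^{\dim\g}$ over the latter.

(c). We do not prove (KW1) for all restricted Lie algebras. Our argument does not cover $p\leq5$, nor arbitrary algebras involving simple algebras of Cartan type other than the Witt algebra. For algebraic groups, the point is to show that such algebras are never encountered.
\end{remarks}

If the semisimple quotient is small, then algebraicity can be dropped altogether.

\begin{TB}
Let $p>5$ and let $\g$ be a restricted Lie algebra with solvable radical $\Rad(\g)$. Suppose $\g/\Rad(\g)$ is a subquotient of a direct product of Lie algebras, each of which is $\gl_n$ with $n<2p$, or $\so_n$ or $\fsp_n$ with $n<3p$, or simple of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$. Then (KW1) holds for $\g$.
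\end{TB}

In particular, for $p>5$ one may take $p>n/2$ in the theorem of \cite{MST19}. The bound obtained in \cite{Shi26} is $p>n^2$.

Two structural results underlie these theorems. Put $O_m=k[X_1,\dots,X_m]/(X_1^p,\dots,X_m^p)$ and $W_m=\Der(O_m)$. Call a Lie algebra \emph{good} if each of its non-abelian chief factors is either the Witt algebra $W_1$, or $S\otimes O_m$ with $m\geq0$ and $S$ a classical simple Lie algebra. Here `classical' includes the exceptional types. Call a Lie algebra \emph{tame} if all its subalgebras are good.

\begin{TC}
Let $p>5$, let $G$ be a smooth affine algebraic group and let $V$ be any finite-dimensional restricted $\Lie(G)$-module. Then the stabiliser in $\Lie(G)$ of a generic vector of $V$ is good.
\end{TC}

We prove a stronger statement, Theorem \ref{GS}, which can be iterated. For groups of small rank it rests on the following extension of a theorem of Strade \cite{Str73} on modules of dimension less than $p$.

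\begin{TD}
Let $p>5$. Then $\gl_n$ for $n<2p$, $\so_n$ and $\fsp_n$ for $n<3p$, and the simple Lie algebras of types $G_2$, $F_4$, $E_6$, $E_7$ and $E_8$ are all tame.
\end{TD}

Several ingredients come from earlier work. The reductions along abelian and Heisenberg ideals in \S\ref{sec:KW} are familiar from \cite{WK71,Duf82,Shi26}; according to \cite[\S1.2]{Shi26}, they are applied at generic characters in \cite{Sca}. The comparison of orbit dimensions with ranks in \S\ref{sec:tensor} goes back to \cite{AVE67}, and is developed for Lie algebras of simple groups in characteristic $p$ in \cite{GG20}. Inequality (\ref{kron}) is of the type used by Kac for quivers \cite{Kac80}, and the descent in \S\ref{sec:GS} uses the castling transformation of \cite{SK77}. Theorem D uses \cite[\S7]{HS16} and the classification of maximal subalgebras in \cite{Pre17,PSt19}. It is related to Strade's study \cite{Str90} of modules of dimension less than $p^2$.

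\section{Notation and preliminaries}

From now on $p>5$. Lie algebras and modules are finite-dimensional. Our references are \cite{Jan03} for algebraic groups and \cite{SF88,Str04} for modular Lie algebras. A Lie algebra is \emph{restrictable} if it admits a $p$-map. This property passes to all quotients, and the numbers $M(\g)$ and $d(\g)$ do not depend on the $p$-map. If $\g$ is restrictable, then $\ad\g$ is a restricted subalgebra of $\gl(\g)$.

A classical simple Lie algebra $S$ is the quotient of $\Lie(G)$ by its centre, where $G$ is simple and simply connected. One has $\Der(S)=\Lie(G_{\mathrm{ad}})$, so $\Der(S)/S$ has dimension at most $1$. All derivations of $W_1$ are inner, and $W_1$ acts faithfully on $O_1/k$, which has dimension $p-1$. A \emph{chief factor} of a Lie algebra $L$ is a minimal ideal of a quotient of $L$. The Jordan--H\"older theorem holds for chief factors.

\begin{theorem}[\cite{Blo69}]\label{block}
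Every non-abelian chief factor of a Lie algebra is isomorphic to $S\otimes O_m$ for some simple Lie algebra $S$ and some $m\geq0$. Moreover $\Der(S\otimes O_m)=(\Der(S)\otimes O_m)\rtimes W_m$.
\end{theorem}

We need the following part of the classification of simple Lie algebras.

\begin{theorem}[\cite{PS08,Str04}]\label{class}
A non-classical simple Lie algebra $S\neq W_1$ has dimension at least $p^2-2$. If $\dim S<p^3-2$, then $S$ is $W(1;2)$, $W_2$, or a Hamiltonian algebra $H(2;\underline1;\Phi)^{(2)}$. In the last two cases the graded algebra of the natural filtration $(S_{(i)})$ lies between $H(2;\underline1)^{(2)}$ and $W_2$.
\end{theorem}

\begin{prop}[{\cite[Props.~7.1 and 7.7]{HS16}}]\label{HS}
Let $L\subseteq\gl(V)$ act irreducibly. If $V$ is self-dual, or if $L\subseteq\fsl(V)$ and $p\nmid\dim V$, then $L$ is semisimple.
\end{prop}

\begin{theorem}[\cite{Pre17,PSt19}]\label{max}
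Let $G$ be simple of exceptional type. A maximal subalgebra of $\Lie(G)$ is the Lie algebra of a maximal connected subgroup, or is isomorphic to $W_1$, or is isomorphic to $(\fsl_2\otimes O_1)\rtimes\mathcal D$ with $\mathcal D\subseteq W_1$.
\end{theorem}

\begin{theorem}[\cite{Zas54,PSk99}]\label{PS}
Let $\g$ be a restricted Lie algebra.
\begin{enumerate}
\item $\U(\g)$ is finite over its centre $Z$, which is a finitely generated domain. It has rank $M(\g)^2$ over $Z$, and embeds in the algebra of $M(\g)\times M(\g)$ matrices over a field. Each maximal ideal in some non-empty open subset of $\operatorname{Spec}Z$ annihilates a simple module of dimension $M(\g)$.
\item $M(\g)\geq p^{d(\g)}$. Equality holds if the radical of some $B_\chi$ is a torus.
\end{enumerate}
\end{theorem}

By (i), $M(\g)$ is unchanged on extending the algebraically closed field $k$, and so is $d(\g)$. We therefore assume that $k$ has infinite transcendence degree over its prime field.

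The data in any given argument are defined over an algebraically closed subfield $k_0$ of finite transcendence degree. A point of an irreducible variety is \emph{generic} if it lies in no proper closed subset defined over $k_0$. Generic points exist in every non-empty open subset, and dominant maps preserve them. Any two are conjugate under $\mathrm{Aut}(k/k_0)$. The properties of stabilisers that we consider are invariant under field automorphisms, so $k_0$ may be enlarged at will.

An \emph{affine $\g$-space over $V$} is a coset $A=a+V$ in a restricted module $\tilde V=V\oplus ka$ with $\g\tilde V\subseteq V$. A restricted module $V$ is itself an affine $\g$-space over $V$. The stabiliser of $b\in A$ is the restricted subalgebra $\g_b=\{x\in\g:xb=0\}$. For $x\in\g$ we write $\rk_V(x)$ for the rank of $x$ on $V$.

\section{Subalgebras of small Lie algebras: Proof of Theorem D}

\begin{lemma}\label{tame}
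\begin{enumerate}
\item Subalgebras, quotients and finite direct products of tame Lie algebras are tame.
\item Let $I$ be an ideal of $L$ with $L/I$ tame. If every simple subquotient of $I$ is classical, for instance if $I$ is solvable, then $L$ is tame.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L\subseteq L_1\times L_2$. The chief factors of $L$ inside $L\cap L_1$ are chief factors of the projection of $L$ to $L_1$, and the remaining ones are those of its projection to $L_2$. This deals with products, and the rest of (i) is clear. In (ii), a non-abelian chief factor of a subalgebra $L'$ which lies inside $L'\cap I$ has the form $S\otimes O_m$, where $S$ is a simple subquotient of $I$.
\end{proof}

\begin{lemma}\label{simple}
Let $S\subseteq\gl(V)$ be simple and irreducible, and let $n=\dim V$. Suppose that $n<2p$ and $p\nmid n$, or that $n<3p$ and $V$ is self-dual. Then $S$ is classical or $W_1$.
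\end{lemma}
\begin{proof}
Suppose not. In the first case $\dim S\leq n^2$, and in the second $\dim S\leq n(n+1)/2$. So $\dim S<p^3-2$, and Theorem \ref{class} applies.

Let $x\in S$ be $\ad$-nilpotent. Some power $x^{p^a}$ commutes with $S$, so $x$ has only one eigenvalue on $V$. This eigenvalue is zero, because $x$ has trace zero and $p\nmid n$, or because $V$ is self-dual. Thus $x$ is nilpotent on $V$, and so $(\ad x)^{2n-1}=0$. The element $\partial$ of $W(1;2)$ is $\ad$-nilpotent with $(\ad\partial)^{p^2-1}\neq0$. As $p^2>6p>2n$, we have $S\neq W(1;2)$.

Hence $\gr S$ contains $H(2;\underline1)^{(2)}$. This has a basis of the monomials $X^aY^b$ with $0\leq a,b<p$, other than $1$ and $X^{p-1}Y^{p-1}$, under the Poisson bracket. We have
\begin{align*}
\{X^2,Y^3\}&=6XY^2, & \{X^2Y,X^aY^a\}&=aX^{a+1}Y^a,\\
\{X^2,XY^2\}&=4X^2Y, & \{XY^2,X^{a+1}Y^a\}&=-(a+2)X^{a+1}Y^{a+1}.
\end{align*}
Starting with $X^2Y$, bracket alternately with $XY^2$ and $X^2Y$, each $p-3$ times. The result is a non-zero multiple of $X^{p-1}Y^{p-2}$. So there is a non-zero commutator in $X^2$ and $Y^3$ of length $3+5(p-3)=5p-12$.

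Lift $X^2$ to $x\in S_{(0)}$ and $Y^3$ to an element of $S_{(1)}$. The same commutator in these lifts is non-zero. The subalgebra $kx+S_{(1)}$ consists of $\ad$-nilpotent elements, so by Engel's theorem it is strictly triangular on $V$. Therefore $5p-12\leq n-1\leq3p-2$, which contradicts $p>5$.
\end{proof}

\begin{proof}[Proof of Theorem D]
Let $L$ be a subalgebra of one of the matrix algebras listed. The kernel of its action on the sum of the composition factors of the natural module is nilpotent, so we may treat these factors separately. In the orthogonal and symplectic cases, a factor which is not self-dual occurs together with its dual, and so has dimension less than $3p/2$. It therefore suffices to prove the following: \emph{if $L\subseteq\gl(V)$ is irreducible, and $n=\dim V$ is less than $2p$, or is less than $3p$ with $V$ self-dual, then $L$ is good.}

We use induction on $n$. If $n\geq p$, then $W_1\subseteq\gl_{p-1}$ is tame by induction.

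First, an observation. Suppose $L'$ is semisimple, and that its minimal ideals $I_i=S_i\otimes O_{m_i}$ are of the types allowed in a good algebra. Suppose also that each $m_i\leq1$, with $m_i=0$ if $n<p$. Then $L'$ is good. Indeed, $L'/\bigoplus I_i$ embeds in $\prod\Der(I_i)/I_i$, which is tame by Theorem \ref{block} and Lemma \ref{tame}.

\emph{Case 1: $V$ is self-dual or $p\nmid n$.} If $V$ is not self-dual, replace $L$ by its projection to $\fsl(V)$, which has the same non-abelian chief factors. Then $L$ is semisimple by Proposition \ref{HS}. Let $I=S\otimes O_m$ be a minimal ideal, and $V_0$ a simple $I$-submodule, of dimension $n_0$ say.

Put $V_{j+1}=V_j+LV_j$. The identity $x(yv)=y(xv)+[x,y]v$ shows that every $I$-composition factor of $V$ is isomorphic to $V_0$. So $n_0\mid n$, and $V_0$ is self-dual if $V$ is. It is non-trivial because $I$ is perfect. By Proposition \ref{HS} the image of $I$ in $\gl(V_0)$ is semisimple. Hence it is $S$, and the kernel is $S\otimes\fm$, where $\fm$ is the maximal ideal of $O_m$. By Lemma \ref{simple}, $S$ is classical or $W_1$.

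The algebra $S\otimes\fm$ has nilpotency class $m(p-1)$, and it kills every $I$-composition factor of $V$. Thus $n\geq n_0(m(p-1)+1)$. As $n<3p$, either $m=0$, or else $m=1$, $n_0=2$, $S=\fsl_2$ and $n\geq 2p$. Now the observation applies.

\emph{Case 2: $n=p$.} We may assume that $L$ contains the scalars $k$. Suppose $L/k$ is semisimple. A minimal ideal $S\otimes O_m$ lies in the classical simple algebra $\psl_p$, which has dimension $p^2-2$. By Theorem \ref{class}, $S$ is classical or $W_1$. Comparing dimensions gives $m\leq1$, and $m=0$ if $S=W_1$. Again the observation applies.

Otherwise, let $\n/k$ be an abelian minimal ideal of $L/k$. If $\n$ is not abelian, it is a Heisenberg algebra. Its simple modules with non-trivial central action have dimension $p^{(\dim\n-1)/2}$, so $\dim\n=3$ and $\n$ is irreducible. Then $L$ acts on $\n/k$ with solvable kernel and with image in $\gl_2$, so $L$ is good.

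If $\n$ is abelian, then $y^p$ is a scalar for each $y\in\n$. So the nilpotent elements form a non-zero hyperplane of $\n$. By irreducibility this is not an ideal. Hence there are $x\in L$ and a nilpotent $f\in\n$ with $[x,f]$ invertible. Since $[x,f^j]=jf^{j-1}[x,f]$, we get $f^{p-1}\neq0$. Thus $k[f]\cong O_1$ is its own centraliser, and it contains $\n$. So $L$ maps to $\Der(k[f])\cong W_1$ with abelian kernel, and is good.

Finally let $G$ be exceptional. We argue by induction on $\dim G$. As $\Lie(G)$ is good, it suffices to show that the subalgebras in Theorem \ref{max} are tame. For the last two kinds this follows from Lemma \ref{tame}. If $H$ is a proper connected subgroup, then $\Lie(H)$ maps with solvable kernel to a product of Lie algebras of adjoint simple groups, of smaller dimension and of rank at most $8$. Those of exceptional type are tame by induction. The others are subquotients of $\gl_9$, or of $\so_n$ or $\fsp_n$ with $n\leq17$.
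\end{proof}

\section{Nilpotent elements acting on tensor products}\label{sec:tensor}

Call a simply connected simple group \emph{large} if it is $\SL_n$ with $n\geq14$, or $\Sp_n$ or $\Spin_n$ with $n\geq21$. Since $p\geq7$, Theorem D shows that $\Lie(G_{\mathrm{ad}})$ is tame for every simple group $G$ which is not large.

Let $G$ be large, with natural module $N$ of dimension $n$. The simple restricted $\Lie(G)$-modules are the modules $L(\lambda)$ with $\lambda$ restricted. We call $N$ and $N^*$ \emph{natural}. We call $L(\lambda)$ \emph{quadratic} if $\lambda$ is $\omega_2$ or $2\omega_1$. For $\SL_n$ we also call the duals of these two modules quadratic, as well as $L(\omega_1+\omega_{n-1})$.

\begin{lemma}\label{rank}
Let $G$ be large, $x\in\Lie(G)$ nilpotent, and $V=L(\lambda)$ a non-trivial restricted module.
\begin{enumerate}
\item If $V$ is natural, then $\dim G\cdot x\leq2n\rk_V(x)$.
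\item If $V$ is not natural, then $\dim V\geq14$ and $\dim G\cdot x\leq7\rk_V(x)$.
\item If $V$ is neither natural nor quadratic, then $\dim G\cdot x\leq\rk_V(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $t=\rk_N(x)$ and let $l$ be the rank of $G$. In type $A$ we have $\dim G\cdot x\leq n^2-(n-t)^2-t\leq2(n-1)t$. In the other types $\dim G\cdot x\leq nt$, since this bounds the dimension of the variety of symmetric, or of alternating, matrices of rank $t$. This proves (i).

Define strongly orthogonal roots $\beta_1,\dots,\beta_R$ and numbers $j$ and $D$ as follows. (In types $B$ and $D$ the rank $t$ is even.)
\begin{center}
\begin{tabular}{lllll}\hline
Type & $\beta_i$ & $R$ & $j$ & $D$\\\hline
$A$ & $\ve_{2i-1}-\ve_{2i}$ & $\lfloor n/2\rfloor$ & $\min(t,R)$ & $n(n-1)$\\
$C$ & $2\ve_i$ & $l$ & $\min(t,R)$ & $n^2/2$\\
$B$, $D$ & $\ve_{2i-1}-\ve_{2i}$ & $\lfloor l/2\rfloor$ & $\min(t/2,R)$ & $n^2/2$\\\hline
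\end{tabular}
\end{center}
Every nilpotent orbit has dimension at most $D$. Together with the bounds above, this gives
\begin{equation}\label{orb}\dim G\cdot x\leq jD/R.\end{equation}

Let $(e_i,h_i,f_i)$ be the $\fsl_2$-triple of $\beta_i$, and put $e=e_1+\dots+e_j$. Then $e^2=0$ and $\rk_N(e)\leq t$, so the Jordan type of $x$ dominates that of $e$. Hence $e$ lies in the closure of the orbit of $x$ \cite{Hes76}, and $\rk_V(x)\geq\rk_V(e)$. In type $D$ one uses the full orthogonal group here. This may twist $V$ by a graph automorphism, which does not affect the estimates below.

Choose distinct non-zero scalars $c_i$ and put $f=\sum_{i\leq j}c_if_i$. Then $f$ is conjugate to $e$, and the subalgebra generated by $e$ and $f$ contains $h_1,\dots,h_j$. So $\ker e\cap\ker f$ is killed by $h_1,\dots,h_j$. It follows that $2\rk_V(e)$ is at least the number of weights $\mu$ of $V$ with $\mu(h_i)\neq0$ for some $i\leq j$.

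Let $\nu$ be the number of weights of $V$ with $\mu(h_i)\neq0$ for some $i\leq R$. The Weyl group induces all permutations of the $\beta_i$. Averaging over these gives $\rk_V(x)\geq j\nu/2R$. By (\ref{orb}),
\[\nu\dim G\cdot x\leq2D\rk_V(x).\]
It remains to show that $\nu\geq2D/7$ in (ii), and that $\nu\geq2D$ in (iii). By Premet's theorem \cite{Pre87}, every dominant weight $\mu\leq\lambda$ is a weight of $V$.

\emph{Type $A$.} After dualising if necessary, represent $\lambda$ by an integer vector with coordinate sum $s$, where $0\leq s\leq n/2$. Let $-b$ be the sum of its negative coordinates. Comparing partial sums shows that
\[(1^{s+c},0,\dots,0,(-1)^c)\leq\lambda\qquad(0\leq c\leq\min(b,2)).\]
Take $c=0$ if $s\geq3$, and $c=\min(b,2)$ otherwise. The weight $\lambda$ is natural if $s+2b=1$ and quadratic if $s+2b=2$. So $V$ has a weight with coordinates in $\{0,\pm1\}$ and support of size $a$, where $a=2$ if $V$ is quadratic, and $3\leq a\leq n/2$ in case (iii).

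Each $a$-subset of the coordinates supports a conjugate of this weight. That conjugate counts towards $\nu$ if the subset separates some pair $\{2i-1,2i\}$. At most $\binom{R}{\lfloor a/2\rfloor}$ subsets separate no pair, and none does so if $a$ is odd and $n$ is even. For $n\geq14$ we obtain:
\begin{itemize}
\item if $a=2$, then $\nu\geq\binom n2-R\geq2D/7$;
\item if $a=3$, then $\nu\geq\binom n3\geq2D$ for even $n$, and $\nu\geq\binom n3-R\geq2D$ for odd $n$;
\item if $a\geq4$, then $\nu\geq\binom{n-1}a\geq\binom{n-1}4\geq2D$.
\end{itemize}

\emph{Types $B$, $C$ and $D$.} Here $2D=n^2$. If $\lambda$ has half-integral coordinates, then $V$ has all the weights of a spin or half-spin module, and half of these do not vanish on $h_1$. So $\nu\geq2^{l-1}\geq n^2$ in type $B$, where $l\geq10$. Likewise $\nu\geq2^{l-2}\geq n^2$ in type $D$, where $l\geq11$.

Otherwise let $s=\sum|\lambda_i|$. Then $V$ is natural if $s=1$ and quadratic if $s=2$. We have $\ve_1+\dots+\ve_a\leq\lambda$, where $a=2$ if $s=2$, and $a\in\{3,4\}$ has the parity of $s$ if $s\geq3$. This weight has $2^a\binom la$ conjugates. At least half of them count towards $\nu$, as one sees by changing the sign of the first non-zero coordinate. Since $l\geq10$ and $n\leq2l+1$, we get $\nu\geq l(l-1)\geq n^2/7$ if $a=2$, and $\nu\geq4\binom l3\geq n^2$ if $a\geq3$.
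\end{proof}

Now let $G=G_1\times\dots\times G_s$, where $s\geq1$ and each $G_i$ is large, with natural module of dimension $n_i$. Let $V_i$ be a non-trivial simple restricted $\Lie(G_i)$-module, and let $Y\neq0$ be a trivial module. Put
\[V=V_1\otimes\dots\otimes V_s\otimes Y.\]

\begin{prop}\label{free}
Suppose that $\dim V\geq2n_i^2$ whenever $V_i$ is natural. If $s=1$, suppose also that $V_1$ is not quadratic. Then some vector of $V$ is killed by no non-zero nilpotent element of $\Lie(G)$.
\end{prop}
\begin{proof}
There are finitely many nilpotent orbits, and they are stable under non-zero scalars \cite{Jan04}. The vectors killed by some element of the orbit of $x\neq0$ therefore form a set of dimension at most $\dim G\cdot x-1+\dim V-\rk_V(x)$. So it suffices to prove, for each nilpotent $x=(x_1,\dots,x_s)$, that
\begin{equation}\label{goal}\sum_i\dim G_i\cdot x_i\leq\rk_V(x).\end{equation}
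Put $r_i=\rk_{V_i}(x_i)$. Since $x_i$ lies in the closure of $G\cdot x$, we have $r_i\leq\rk_V(x)\dim V_i/\dim V$. Each $V_i$ has dimension at least $14$.

Suppose no $V_i$ is natural. For $s=1$ apply Lemma \ref{rank}(iii). For $s\geq2$, Lemma \ref{rank}(ii) bounds the left side of (\ref{goal}) by $7s\cdot14^{1-s}\rk_V(x)$, which suffices.

So let $V_1$ be a natural factor of largest dimension, say $n$. Write $V=V_1\otimes U$ and $u=\dim U$, so that $u\geq2n$. Let $x'=(x_2,\dots,x_s)$ and $\rho=\rk_U(x')$. Let $(na_1,na_2,\dots)$ and $(ub_1,ub_2,\dots)$ be the transposes of the Jordan types of $x_1$ on $V_1$ and of $x'$ on $U$. Then $\sum a_i=\sum b_i=1$, and
\[\rk_V(x)=nu\Big(1-\sum a_ib_i\Big),\qquad\dim G_1\cdot x_1\leq n^2\Big(1-\sum a_i^2\Big).\]
Using $2a_ib_i\leq a_i^2+b_i^2$ and $n^2\leq nu/2$, we deduce that
\begin{equation}\label{kron}
\rk_V(x)-\dim G_1\cdot x_1\geq\frac{nu}2\Big(1-\sum b_i^2\Big)\geq\frac{nu}2(1-b_1)=\frac{n\rho}2.
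\end{equation}

This settles the case $s=1$. If $s=2$ and $V_2$ is natural, then $\dim G_2\cdot x_2\leq n_2^2(1-\sum b_i^2)$ with $n_2^2\leq nu/2$, so the first inequality of (\ref{kron}) suffices. If $s=2$ and $V_2$ is not natural, then $\dim G_2\cdot x_2\leq7\rho\leq n\rho/2$.

Finally let $s\geq3$. For $i\geq2$, Lemma \ref{rank} gives $\dim G_i\cdot x_i\leq2nr_i\leq2n\rho\cdot14^{2-s}$. The sum of these $s-1$ terms is at most $4n\rho/14\leq n\rho/2$.
\end{proof}

We need to pass from linear to affine actions.

\begin{lemma}\label{affine}
Let $G$ be a product of large groups and $A$ an affine $\Lie(G)$-space over $V$.
\begin{enumerate}
\item If some vector of $V$ is killed by no non-zero nilpotent element, then the stabiliser of a generic point of $A$ is abelian.
\item Suppose $G$ is simple and $V$ is a submodule of a direct sum $V'$ of copies of $H^0(\lambda)$, where $L(\lambda)$ is natural or quadratic. Then $A$ is equivariantly isomorphic to a coset of $V$ in $V'$. In particular, if $V=V'$ then $A$ has a fixed point.
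\end{enumerate}
\end{lemma}
\begin{proof}
(i) The projectivised nilpotent cone is complete. So the vectors of $\tilde V$ killed by some non-zero nilpotent element form a closed cone, which is proper by hypothesis. As $k^\times A$ is dense in $\tilde V$, this cone does not contain $A$. A restricted Lie algebra without non-zero nilpotent elements is a torus.

(ii) For restricted $\lambda$, the first restricted cohomology group of $\Lie(G)$ with coefficients in $H^0(\lambda)$ vanishes unless $\lambda=p\omega_\alpha-\alpha$ for a simple root $\alpha$; see \cite{Jan91} or \cite[Thm.~3.1]{BNP04}. Such a weight has a coefficient $p-2\geq5$. So the extension $\tilde V$ splits after pushing out along $V\to V'$.
\end{proof}

\begin{lemma}\label{quad}
Let $G$ be large, $V_1$ quadratic, and $A$ an affine $\Lie(G)$-space over $V_1^{\oplus w}$, where $w\geq1$. Exclude the case where $G=\SL_n$, $w=1$ and $V_1$ is $S^2N$, $\bigwedge^2N$ or the dual of one of these. Then every simple subquotient of the stabiliser $\fk$ of a generic point of $A$ is isomorphic to $\fsl_2$.
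\end{lemma}
\begin{proof}
We use the following remark. If $X\in\End(N)$ is diagonalisable and $[x,X]$ is a scalar, then $[x,X]=0$.

Suppose $V_1$ has the highest root as its highest weight, or that $G$ is orthogonal and $V_1=L(2\omega_1)$. Then $V_1$ is $\Lie(G)$, or the space of traceless self-adjoint operators, taken modulo any scalars it contains. Each of these spaces contains an operator with $n$ distinct eigenvalues. By the remark and Lemma \ref{affine}(i), $\fk$ is abelian.

Suppose $G=\Sp_n$ and $V_1=L(\omega_2)$. Then $H^0(\omega_2)$ is the space of self-adjoint operators modulo scalars, and $V_1$ is the image of the traceless ones. By Lemma \ref{affine}(ii), $\fk$ fixes a generic element of a coset of $V_1$ in $H^0(\omega_2)$. Such an element is represented by a diagonalisable operator with $n/2$ eigenspaces, each a non-degenerate plane. So $\fk\subseteq\fsl_2^{\,n/2}$.

In the remaining cases $G=\SL_n$ and $w\geq2$. By Lemma \ref{affine}(ii) we may assume that $\fk$ fixes a generic pair of forms $B_1,B_2$ on $N$, both symmetric or both alternating. If they are symmetric, then $\fk$ commutes with $B_1^{-1}B_2$, which has distinct eigenvalues, so $\fk$ is abelian. If they are alternating and $n$ is even, then $\fk\subseteq\fsl_2^{\,n/2}$ as above.

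Let them be alternating with $n=2l+1$. Consider the $t\in k$ for which $B_1+tB_2$ has a one-dimensional radical, and let $K$ be the span of these radicals. Two such radicals are orthogonal under every form of the pencil, so $K$ is isotropic. Also $\dim K\geq l+1$. Indeed, this is an open condition, and it holds for the pencil $\sum_{i=1}^l(\xi_i-t\xi_{i-1})\wedge\eta_i$ in coordinates $\xi_0,\dots,\xi_l,\eta_1,\dots,\eta_l$. Hence $K=K^\perp$ for a form of rank $n-1$ in the pencil. Now $\fk$ preserves each radical, so $[\fk,\fk]$ kills $K$ and maps $N$ into $K^\perp=K$. Thus $\fk$ is solvable.
\end{proof}

\section{Generic stabilisers: Proof of Theorem C}\label{sec:GS}

We now introduce a class of Lie algebras which contains those of algebraic groups, and which we shall show is closed under taking generic stabilisers.

\begin{defn}
A restricted Lie algebra $\g$ is \emph{admissible} if there are a $p$-nilpotent restricted ideal $\fu$, large groups $G_1,\dots,G_q$ with $q\geq0$, and a restricted homomorphism $\bigoplus_i\Lie(G_i)\to\g/\fu$, such that:
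\begin{itemize}
\item the image $\fb_i$ of each $\Lie(G_i)$ is a non-zero ideal of $\g/\fu$;
\item the quotient of $\g/\fu$ by $\fb=\sum\fb_i$ is tame.
\end{itemize}
Let $n_i$ be the dimension of the natural module of $G_i$. We write $\sigma(\g)$ for the least possible value of $\sum n_i$.
\end{defn}

An admissible Lie algebra is clearly good.

\begin{lemma}\label{adm}
\begin{enumerate}
\item Let $\g$ be admissible. Suppose $\h$ is a restricted quotient of $\g$, or a restricted subalgebra containing $[\g,\g]$, or an extension of $\g$ by a $p$-nilpotent ideal. Then $\h$ is admissible and $\sigma(\h)\leq\sigma(\g)$.
\item Direct products of admissible algebras are admissible, and $\sigma$ is subadditive. The algebras $\gl_n$, $\so_n$ and $\fsp_n$ are admissible, with $\sigma\leq n$.
\item Let $\g$ be admissible with $\fu=0$, and let $\h$ be a restricted subalgebra containing $\fb_i$ for all $i>s$. Suppose every simple subquotient of $\h\cap(\fb_1+\dots+\fb_s)$ is classical. Then $\h$ is admissible and $\sigma(\h)\leq\sum_{i>s}n_i$.
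\item The Lie algebra of any smooth affine algebraic group is admissible.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts (i) and (ii) follow from Lemma \ref{tame} and Theorem D, since each $\fb_i$ is perfect.

For (iii), put $\fb'=\sum_{i>s}\fb_i$. The ideal $(\h\cap\fb)/\fb'$ of $\h/\fb'$ has only classical simple subquotients, and the corresponding quotient embeds in $\g/\fb$. So $\h/\fb'$ is tame by Lemma \ref{tame}(ii).

For (iv), we may assume $G$ is connected. Take $\fu=\Lie(R_u(G))$, and let the $G_i$ be those simply connected covers of the simple factors of $G/R_u(G)$ which are large. The quotient by $\fb$ maps with abelian kernel to the product of the Lie algebras of the adjoint groups of the other factors. So it is tame.
\end{proof}

\begin{theorem}\label{GS}
Let $\g$ be admissible and let $a$ be a generic point of an affine $\g$-space $A$. Then $\h=\g_a$ is admissible, and $\sigma(\h)\leq\sigma(\g)$.
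\end{theorem}
\begin{proof}
We use induction on $\sigma(\g)$, and then on $\dim A$. Let $V\neq0$ be the module of translations of $A$, and choose $\fu$ and the $G_i$ with $\sum n_i=\sigma(\g)$.

\emph{Step 1: We may assume that $V$ is simple and $\fu=0$.} Let $V'$ be a proper non-zero submodule. The image of $a$ in $A/V'$ is generic, so by induction its stabiliser $\h'$ is admissible with $\sigma(\h')\leq\sigma(\g)$. The fibre $a+V'$ is an affine $\h'$-space, in which $a$ is generic and has stabiliser $\h$. So induction applies again.

Now let $V$ be simple. Then $\fu V=0$, so $\fu a$ is a submodule of $V$ which does not depend on $a$. If $\fu a=V$, then $\g=\h+\fu$. So $\h/(\h\cap\fu)\cong\g/\fu$, and we are done by Lemma \ref{adm}(i). Otherwise $\fu$ acts trivially on $A$, and by the same lemma we may factor it out.

\emph{Step 2: A tensor decomposition.} Number the $\fb_i$ so that exactly $\fb_1,\dots,\fb_s$ act non-trivially on $V$. The others act on $A$ by translations. Being perfect, they act trivially and lie in $\h$. If $s=0$ we are done by Lemma \ref{adm}(iii), so let $s\geq1$.

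Let $\fa_i$ be $\gl_{n_i}$ if $G_i$ has type $A$, and $\Lie(G_i)$ otherwise. Each $x\in\g$ induces on $\fb_i$ the same derivation as some $x_i\in\fa_i$. Let $L=V_1\otimes\dots\otimes V_s$ be a simple $\fb$-submodule of $V$. Each $V_i$ extends to $\fa_i$. If $\varphi:L\to V$ is a $\fb$-homomorphism, then so is $x\varphi-\varphi\sum x_i$. Hence the $L$-isotypic part of the $\fb$-socle of $V$ is $\g$-stable. It follows that
\[V=V_1\otimes\dots\otimes V_s\otimes Y,\]
with $\fb$ trivial on $Y$, and that $x$ acts as $\sum x_i$ plus an endomorphism of $Y$.

If Proposition \ref{free} applies, then $\h\cap(\fb_1+\dots+\fb_s)$ is abelian by Lemma \ref{affine}(i). If Lemma \ref{quad} applies, then this intersection has only classical simple subquotients. Either way, Lemma \ref{adm}(iii) finishes the proof.

Two cases remain. After renumbering and applying a graph automorphism, and writing $N$ for the natural module of $G_1$ and $n=\dim N$, they are:
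\begin{itemize}
\item[(a)] $s=1$, $G_1=\SL_n$, and $V$ is $S^2N^*$ or $\bigwedge^2N^*$;
\item[(b)] $V=N\otimes U$, where $\fb_1$ is trivial on $U$ and $u=\dim U<2n$.
\end{itemize}
In both cases $\fb_1=\Lie(G_1)$ and $V_1=H^0(\lambda)$. By Lemma \ref{affine}(ii), $\fb_1$ has a fixed point in $A$. It is unique, since $V^{\fb_1}=0$. For the same reason it is fixed by $\g$. So we may take $A=V$.

\emph{Step 3: Case (a).} The action on $V$ factors through a restricted homomorphism $\g\to\gl(N)$. This embeds $\g$ in $\gl(N)\times\g/\fb_1$ as a subalgebra containing the derived algebra. By Lemma \ref{adm}(i), it suffices to treat the stabiliser in this product. The stabiliser in $\gl(N)$ of a generic form is $\so_n$, or $\fsp_n$, or an extension of $\gl_1\times\fsp_{n-1}$ by a $p$-nilpotent ideal. Since $\sigma(\g/\fb_1)\leq\sigma(\g)-n$, we are done by Lemma \ref{adm}(ii).

\emph{Step 4: Case (b).} We first reduce to a direct product. Put $\fa=\fa_1$, and let $\hat\g$ be the set of triples $(x,y,y')\in\g\times\fa\times\gl(U)$ such that $x$ acts on $V$ as $y\otimes1+1\otimes y'$. By Step 2 this is a restricted central extension of $\g$. Each $\fb_i$ lifts to an ideal of $\hat\g$, with $y'=0$ if $i=1$ and $y=0$ otherwise. Then $\g'=\hat\g/\fb_1$ acts on $U$, and it is admissible with $\sigma(\g')\leq\sigma(\g)-n$. Moreover $\hat\g$ embeds in $\fa\times\g'$ as a subalgebra containing the derived algebra. By Lemma \ref{adm}(i), we may replace $\g$ by $\fa\times\g'$.

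Regard $a$ as a generic linear map $\varphi:U^*\to N$. Then $\h$ consists of the pairs $(y,x)\in\fa\times\g'$ with $y\varphi=\varphi x$.

Suppose $u\geq n$. Then $\varphi$ is surjective, so $y$ is determined by $x$. The kernel $K$ of $\varphi$ is a generic subspace of dimension $u-n<n$. Its stabiliser $\g'_K$ is isomorphic to the stabiliser in $\gl_{u-n}\times\g'$ of a generic element of $\Hom(k^{u-n},U^*)$. Since
\[\sigma(\gl_{u-n}\times\g')\leq(u-n)+\sigma(\g)-n<\sigma(\g),\]
induction shows that $\g'_K$ is admissible with $\sigma(\g'_K)<\sigma(\g)$. If $\fa=\gl(N)$, then $\h\cong\g'_K$. Otherwise $\h$ is the stabiliser in $\g'_K$ of the form on $U^*/K$ pulled back from $N$. This is a generic symmetric or alternating form, so we are done by induction.

Suppose $u<n$. Then $\varphi$ is injective, with image $E$ say. If $\fa=\gl(N)$, then $\h$ maps onto $\gl(N/E)\times\g'$ with $p$-nilpotent kernel $\Hom(N/E,E)$, and we are done.

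Otherwise, pull back the form on $N$ to a form $\beta$ on $U^*$. This is generic, so by induction $\g'_\beta$ is admissible with $\sigma(\g'_\beta)\leq\sigma(\g)-n$. The radical $R=E\cap E^\perp$ has dimension at most $1$. Let $\fa'$ be the orthogonal or symplectic Lie algebra of $E^\perp/R$.

The natural map $\h\to\fa'\times\g'_\beta$ is surjective. To see this, write $N=E_0\perp(R\oplus R')\perp F$ with $E=E_0\oplus R$ and $R'$ dual to $R$; every skew endomorphism of $E$ extends to an element of $\fa$ which kills $F$. The kernel of the map acts trivially on $R$, $R^\perp/R$ and $N/R^\perp$, so it is $p$-nilpotent. Lemma \ref{adm} now completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem C]
Combine Lemma \ref{adm}(iv) and Theorem \ref{GS}.
\end{proof}

\section{The maximal dimension of simple modules: Proofs of Theorems A and B}\label{sec:KW}

Throughout this section $\g$ is a restrictable Lie algebra with centre $\z$, and we assume that $\bar\g=\ad\g\cong\g/\z$ is admissible. We say that $\g$ \emph{reduces} if there are an integer $c\geq0$ and a restrictable Lie algebra $\g_1$ of smaller dimension, with $\ad\g_1$ admissible, such that
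\[M(\g)\leq p^cM(\g_1)\qquad\text{and}\qquad d(\g)\geq c+d(\g_1).\]

\begin{lemma}\label{abelian}
If $\g$ has a non-zero abelian ideal $\fa$ which is not a central line, then $\g$ reduces.
\end{lemma}
\begin{proof}
For $x\in\fa$ the element $x^p$ is central in $\U(\g)$, and these elements generate a polynomial subalgebra. On a simple module $V$, each $x\in\fa$ therefore has a single eigenvalue $\lambda(x)$, with $\lambda\in\fa^*$. By Theorem \ref{PS}(i), we can choose $V$ of dimension $M(\g)$ with $\lambda$ generic.

Let $\g^\lambda=\{y\in\g:\lambda([y,\fa])=0\}$. This is a restricted subalgebra, of codimension $c$ say. Put $\g_1=\g^\lambda/\ker\lambda$. The hypothesis on $\fa$ gives $\dim\g_1<\dim\g$. Now $\ad\g_1$ is a restricted quotient of the stabiliser of $\lambda$ in $\bar\g$. So it is admissible, by Theorem \ref{GS}.

The $\lambda$-eigenspace of $\fa$ in $V$ is non-zero and $\g^\lambda$-stable. A simple submodule $V_0$ of it is a $\g_1$-module. The module $V$ is a quotient of the module induced from $V_0$ to the appropriate reduced enveloping algebra of $\g$. Hence $\dim V\leq p^c\dim V_0\leq p^cM(\g_1)$.

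Choose $\chi_1\in\g_1^*$ with $B_{\chi_1}$ of maximal rank. We may take it to be non-zero on the line $\fa/\ker\lambda$, and scale it to agree there with $\lambda$. Extend it to $\chi\in\g^*$. Then $\fa$ is isotropic for $B_\chi$, with orthogonal space $\g^\lambda$. So $B_\chi$ has rank $2c+2d(\g_1)$.
\end{proof}

\begin{lemma}\label{heis}
If $\Rad(\g)\neq\z$, then $\g$ reduces.
\end{lemma}
\begin{proof}
By Lemma \ref{abelian}, we may assume that every non-zero abelian ideal is a central line. Let $\n/\z$ be an abelian minimal ideal of $\bar\g$. Then $\n$ is a Heisenberg algebra with centre $\z=kz$. Write $\n=E\oplus\z$ with $\dim E=2c$, and put $\g_1=\{x\in\g:[x,E]\subseteq E\}$. This is a restricted subalgebra. Since the bracket on $E$ is non-degenerate, $\g=E\oplus\g_1$. Thus $\ad\g_1$ is a restricted quotient of $\g_1/\z\cong\bar\g/(\n/\z)$, and so is admissible.

By Theorem \ref{PS}(i) there is a simple module $V$ of dimension $M(\g)$ on which $z$ is non-zero. Rescale $z$ so that it acts as $1$. For $x\in\n$ the element $x^p$ is central in $\U(\g)$. So the image of the Weyl algebra $\U(\n)/(z-1)$ in $\End(V)$ is a full matrix algebra of degree $p^c$. Accordingly $V=k^{p^c}\otimes V_0$.

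As $p\neq2$, the symmetrised quadratic elements of the Weyl algebra form a copy of $\fsp(E)$. This gives a Lie homomorphism $q$ from $\g_1$ to the Weyl algebra, with $[q(x),e]=[x,e]$ for $e\in E$. The map $x\mapsto x-q(x)$ is a representation of $\g_1$ commuting with $\n$, and it makes $V_0$ a simple $\g_1$-module. Hence $M(\g)\leq p^cM(\g_1)$.

Finally, choose $\chi$ with $\chi(E)=0$ and $\chi(z)\neq0$, such that $B_\chi$ has maximal rank on $\g_1$. Then $E$ is non-degenerate and orthogonal to $\g_1$, so $d(\g)\geq c+d(\g_1)$.
\end{proof}

\begin{lemma}\label{classical}
Suppose $\bar\g$ is semisimple and has a minimal ideal $\bar I=S\otimes O_m$ with $S$ classical. Then $\g$ reduces.
\end{lemma}
\begin{proof}
Let $I$ be the preimage of $\bar I$ in $\g$. Let $\ft\subseteq S$ be the span of the coroots $h_\alpha$, and let $\hat\ft$ be the preimage of $\ft\otimes1$. Then $\hat\ft$ is nilpotent, and it acts trivially on $\z$ and on $\g/I$. Its generalised weight spaces give a decomposition
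\[\g=\n^-\oplus\fc\oplus\n^+.\]
Here $\fc$ has weight zero, while $\n^\pm$ maps isomorphically onto the sum of the spaces $S_{\pm\alpha}\otimes O_m$ with $\alpha>0$.

To justify this, note that a sum of one or two positive roots pairs with some coroot to give a non-zero integer of absolute value at most $6$. So it does not vanish on $\ft$. It also follows that $\n^+$ and $\n^-$ are subalgebras normalised by $\fc$.

The subalgebra $\fc$ is self-normalising, hence restricted. Since $\bar\g$ is semisimple, $\fu=0$ and the ideals $\fb_i$ of $\bar\g$ are simple. The image of $\fc$ in $\bar\g$ contains every $\fb_i\neq\bar I$, and meets $\bar I$ in an abelian subalgebra. So $\ad\fc$ is admissible, by Lemma \ref{adm}(iii) and (i). We take $\g_1=\fc$ and $c=\dim\n^-$.

Identify $\fc^*$ with the annihilator of $\n^-\oplus\n^+$ in $\g^*$. Choose $\tau\in\ft^*$ with $\tau(h_\alpha)\neq0$ for all $\alpha$, and let $\int:O_m\to k$ be the coefficient of the top monomial. Let $\chi_0\in\fc^*$ vanish on $\z$ and induce $\tau\otimes\int$ on $\ft\otimes O_m$. Then $B_{\chi_0}$ is non-degenerate on $\n^-\oplus\n^+$. The same holds for generic $\chi\in\fc^*$, so $d(\g)\geq c+d(\fc)$.

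We claim that $\mathrm{Aut}(\g)\cdot\fc^*$ is dense in $\g^*$. Let $e\in I$ lift $y\otimes f$, where $y$ is a long root element of $S$ and $f\in O_m$. We have $(\ad y)^3=0$ on $\Der(S)$. By Theorem \ref{block}, $(\ad e)^3$ therefore vanishes on $\bar\g$, and $(\ad e)^4$ vanishes on $\g$. As $p>6$, each $\exp(t\ad e)$ is an automorphism of $\g$. Choose such elements $e_1,\dots,e_r$ spanning $I$ modulo $\z$. The differential of the map
\[(t_1,\dots,t_r,\chi)\mapsto\exp(t_1\ad e_1)\cdots\exp(t_r\ad e_r)\cdot\chi\]
at $(0,\chi_0)$ has image $\fc^*+I\cdot\chi_0=\g^*$. This proves the claim.

Let $y_1,\dots,y_c$ be a basis of $\n^-$, and put $\xi_i=y_i^p-y_i^{[p]}$. By the PBW theorem, the left module $P=\U(\g)/\U(\g)\n^+$ is also a free right module of rank $p^c$ over $k[\xi_1,\dots,\xi_c]\otimes\U(\fc)$. By Theorem \ref{PS}(i), the image of $\U(\g)$ in $\End(P)$ then embeds in the matrices of degree $D=p^cM(\fc)$ over a field.

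Let $J$ be the ideal of $\U(\g)$ generated by all values of the standard polynomial of degree $2D$. By the Amitsur--Levitzki theorem $JP=0$, so $J\subseteq\U(\g)\n^+$. Hence the ideal $\gr J$ of $k[\g^*]$ vanishes on $\fc^*$. It is stable under $\mathrm{Aut}(\g)$, so it is zero by the claim. Thus $\U(\g)$ satisfies the standard identity of degree $2D$. So does $\End(V)$ for each simple module $V$, which forces $\dim V\leq D$.
\end{proof}

\begin{theorem}\label{main}
If $\g$ is restrictable and $\ad\g$ is admissible, then $M(\g)=p^{d(\g)}$.
\end{theorem}
\begin{proof}
By Theorem \ref{PS}(ii) we need only prove that $M(\g)\leq p^{d(\g)}$. We use induction on $\dim\g$, and may assume that $\g$ does not reduce. By Lemmas \ref{heis} and \ref{classical}, the good algebra $\bar\g$ is semisimple, and all its minimal ideals are isomorphic to $W_1$. As $W_1$ has only inner derivations, $\bar\g$ is a direct sum of copies of $W_1$. Their preimages in $\g$ commute with one another, because $W_1$ is perfect.

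The algebra $W_1$ has the basis $e_a=(1+X)^{a+1}\partial$, for $a\in\mathbb F_p$. Here $e_0$ is toral and $[e_a,e_b]=(b-a)e_{a+b}$. Let $t_i\in\g$ lift the element $e_0$ of the $i$th copy. The derivation $(\ad t_i)^p-\ad t_i$ maps $\g$ into $\z$. It therefore kills $[\g,\g]+\z=\g$. By Jacobson's theorem, $\g$ has a $p$-map for which $\z+\sum kt_i$ is a torus.

Let $\chi$ vanish on $\z$ and on the non-zero weight spaces of this torus, and let $\chi(t_i)=1$ for all $i$. Since $[e_a,e_{-a}]=-2ae_0$, the radical of $B_\chi$ is exactly this torus. Now apply Theorem \ref{PS}(ii).
\end{proof}

\begin{proof}[Proof of Theorems A and B]
We may first extend $k$. In Theorem A, the algebra $\g$ is admissible by Lemma \ref{adm}(iv) and (i). In Theorem B it is tame, by Theorem D and Lemma \ref{tame}, and so again admissible. In both cases $\ad\g$ is admissible by Lemma \ref{adm}(i), and Theorem \ref{main} applies.
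\end{proof}

\section{Examples}

We finish with two examples which account for the form of Theorems C and D. The first shows that the word `generic' cannot be removed from Theorem C.

\begin{example}
Let $S$ be any simple Lie algebra, and let $\GL(S)$ act on $\Hom(\bigwedge^2S,S)$. The stabiliser in $\gl(S)$ of the Lie bracket is $\Der(S)$, which has $S$ as a chief factor. So every simple Lie algebra occurs in the stabiliser of a suitable vector.
\end{example}

The second shows that chief factors which are not simple must be allowed in Theorem D.

\begin{example}
Let $\fsl_2\otimes O_1$ act on $k^2\otimes O_1$. It preserves the product of the symplectic form on $k^2$ with the form $(a,b)\mapsto\int ab$ on $O_1$. Let $f\partial\in W_1$ act on $O_1$ as $f\partial+\frac12f'$. This also preserves the form, since $\int(fab)'=0$. We obtain an embedding of $(\fsl_2\otimes O_1)\rtimes W_1$ in $\fsp_{2p}$. Its chief factors are $\fsl_2\otimes O_1$ and $W_1$.
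\end{example}

\end{document}
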